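\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[english]{babel}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{{\bf E}}
\def\Prb{{\bf P}}
\def\eps{\varepsilon}
\def\bV{\overline V}
\def\bH{\overline H}
\def\bm{\overline m}
\def\cT{{\cal T}}
\def\cW{{\cal W}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Homogenization of the viscous G-equation\\ in a stationary ergodic incompressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We homogenize the viscous G-equation, a semilinear PDE whose Hamiltonian has linear growth and is not coercive, in a random incompressible flow. The flow is bounded, Lipschitz, stationary and ergodic. Its amplitude and the dimension are arbitrary, and no mixing is assumed. Its mean must be slower than the laminar flame speed, and a counterexample shows that this condition is sharp.\\
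The proof rests on a linear bound for the travel time of a controlled diffusion, which we obtain from an approximate chain rule for mollified subsolutions.
\end{abstract}

\section{Introduction}
Homogenizing a front equation means finding the speed at which an interface advances, on large scales, through a medium which varies on small ones. In the G-equation of turbulent combustion, the interface is carried by an incompressible flow and burns through it at unit speed; see Xin, Yu and Ronney \cite{XYR} for a survey. Wherever the flow is faster than the flame, the Hamiltonian fails to be coercive. For the inviscid equation this difficulty has been overcome, by Cardaliaguet, Nolen and Souganidis \cite{CNS} and Xin and Yu \cite{XY} for periodic flows, by Nolen and Novikov \cite{NN} for a class of planar random flows, and by Cardaliaguet and Souganidis \cite{CS} for stationary ergodic flows with small mean. See also Burago, Ivanov and Novikov \cite{BIN} for time dependent flows, and Cooperman \cite{Coo} for rates of convergence.

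The viscous equation has been studied in periodic flows, see Liu, Xin and Yu \cite{LXY}. As far as we know, its homogenization in stationary ergodic flows has remained open. The theory of convex viscous Hamilton--Jacobi equations of Lions and Souganidis \cite{LS}, Kosygina, Rezakhanlou and Varadhan \cite{KRV}, Armstrong and Souganidis \cite{AS} and Armstrong and Tran \cite{AT} requires a superlinear Hamiltonian. Armstrong and Cardaliaguet \cite{AC} allow linear growth, but they assume coercivity, a structural condition which yields gradient bounds, and a finite range of dependence. Recently Jin \cite{Jin} has shown that, for quasiconvex Hamiltonians, adding viscosity can destroy stochastic homogenization. Our purpose is to settle the question for the G-equation.

The problem which we consider is
\begin{equation}\label{pde}
\left\{
\begin{aligned}
\partial_tu^\eps&=L_\eps u^\eps+H\Big(Du^\eps,\frac x\eps\Big),\quad x\in\R^d,\ t>0,\\
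u^\eps(x,0)&=g(x),\quad x\in\R^d,
\end{aligned}
\right.
\end{equation}
where $L_\eps=\eps\dv\big(A(x/\eps)D\,\cdot\,\big)$ and the coefficients are random. The viscous G-equation is the case
\begin{equation}\label{Geq}
A=I,\qquad H(p,x)=|p|+V(x)\cdot p,\qquad \dv V=0 .
\end{equation}
We prove almost sure, locally uniform homogenization whenever $|\E V|<1$. For each prescribed mean of length at least one, we construct a flow for which homogenization fails.

The main step is to bound the time which a controlled diffusion needs to reach a given ball. Without viscosity one can compose a subsolution with any increasing function, isolate one of its sublevel sets, and apply the isoperimetric inequality to that set, as in \cite{CNS,CS}. Viscosity only permits convex compositions, whereas small sublevel sets call for concave ones.

Our way round this resembles the scheme by which Pardoux and Sow \cite{PS}, building on Hairer and Pardoux \cite{HP}, homogenize periodic semilinear equations whose diffusion degenerates in part of the space. They apply It\^o's formula to a mollified function. The resulting defect is small off an exceptional set and merely bounded on it, and nondegeneracy is invoked only for the limit problem. Here it is coercivity which degenerates in part of the space. We prove a chain rule for a mollified subsolution, whose defect is small on most balls and bounded on the others, and we use isoperimetry only in the limit. The balls on which three different levels meet are controlled by counting along lines, a device of Cheeger, Kleiner and Naor \cite{CKN}. The passage from travel times to homogenization follows \cite{AS,AT,CS}, and the counterexample adapts a construction of Ziliotto \cite{Zil}.

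Section 2 gives the assumptions and the properties of the travel time. Our two theorems are stated and proved in section 3. They rely on two propositions, whose proofs occupy section 4.

\section{Controlled diffusions in a random flow}
Throughout, $d\ge2$, and $(\Omega,{\cal F},\Prb)$ is a probability space with a measurable ergodic group $(\tau_x)_{x\in\R^d}$ of measure preserving maps. A random field $\varphi$ is stationary if $\varphi(x+z,\omega)=\varphi(x,\tau_z\omega)$. We usually omit $\omega$. The ergodic theorem (see \cite{Kre}) will be used in the following form: if $\varphi$ is bounded and stationary, then almost surely
\begin{equation}\label{ergodic}
\varphi(r\,\cdot)\longrightarrow\E\varphi(0)\quad\text{weakly-$*$ in }L^\infty(\R^d),\text{ as }r\to\infty .
\end{equation}
We write $B_r(y)$ for the open ball, $B_r=B_r(0)$, and $\fint$ for an average.

\subsection{Assumptions and preliminary results}
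We say that {\bf (H1)} holds if $A$, $H(p,\cdot)$ and $V$ are stationary and satisfy the following conditions, for some constant $M\ge1$.

\medskip\noindent
{\bf (H1.1)} The matrix $A$ is symmetric, $M^{-1}I\le A\le MI$, and its first and second derivatives are bounded by $M$.

\medskip\noindent
{\bf (H1.2)} The function $H(\cdot,x)$ is convex and positively homogeneous of degree one, and
$$|H(p,x)|\le M|p|,\qquad |H(p,x)-H(p,x')|\le M|p|\,|x-x'| .$$

\noindent
{\bf (H1.3)} The vector field $V$ is bounded by $M$, is $M$-Lipschitz, and
$$\dv V=0,\qquad H(p,x)\ge|p|+V(x)\cdot p .$$

\noindent
{\bf (H1.4)} The mean $\bV=\E V(0)$ satisfies $|\bV|<1$.

\medskip
Besides \eqref{Geq}, this covers any positive viscosity coefficient, and variable or anisotropic flame speeds. By (H1.2), $H(\cdot,x)$ is subadditive and $M$-Lipschitz. The letters $C,c$ denote positive constants which depend only on $d$, $M$ and $|\bV|$. By (H1.1),
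\begin{equation}\label{Lbound}
|L_\eps\varphi|\le C\big(|D\varphi|+\eps|D^2\varphi|\big).
\end{equation}

We measure the distance from $V$ to its mean, at scale $r$ around $y$, by
$$\Theta(y,r)=\frac1r+\sup\Big\{\Big|\int_{B_2}f(x)\big(V(y+rx)-\bV\big)dx\Big|\ :\ \|f\|_{W^{1,1}(B_2)}\le1\Big\}.$$
This is a continuous function of $(y,r)$. For $\vartheta>0$ let
$$R(y)=\inf\{s\ge1:\ \Theta(y,r)\le\vartheta\text{ for all }r\ge s\},\qquad R^*(t)=\sup_{|y|\le t}R(y).$$
The field $R$ is stationary. It is not assumed to have any moment.

\begin{lemma}\label{lem:R}
For each $\vartheta>0$, almost surely $R^*(t)/t\to0$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Let $\eta>0$. The translates of $f{\bf1}_{B_2}$ by vectors of length at most $1/\eta$, where $\|f\|_{W^{1,1}(B_2)}\le1$, form a relatively compact subset of $L^1(\R^d)$. By \eqref{ergodic}, $\sup_{|y|\le r/\eta}\Theta(y,r)\to0$ as $r\to\infty$. Hence $R^*(t)\le\eta t$ for large $t$.
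\end{proof}

The following deterministic estimate is the heart of the paper. It is proved in section \ref{sec:proofs}, where the only lower bound on $A$ which we use is $A\ge0$.

\begin{proposition}\label{prop:travel}
There are constants $K\ge1$, $\vartheta>0$ and $C$, depending only on $d$, $M$ and $|\bV|$, with the following property. Let $w\ge0$ be globally Lipschitz on $\R^d$, vanish on $B_K(y)$, and satisfy
\begin{equation}\label{subsol}
|Dw|\le\dv(ADw)+V\cdot Dw+1
\end{equation}
in the sense of distributions in the open set $\{w>0\}$. Then
$$w(x)\le C\big(|x-y|+R(y)\big),\qquad x\in\R^d .$$
\end{proposition}

\noindent We fix these values of $K$ and $\vartheta$ until the end of section 3.

\subsection{The travel time equation}
For $0<\lambda\le1$ and $y\in\R^d$, consider the exterior problem
\begin{equation}\label{discounted}
\left\{
\begin{aligned}
&\lambda m_\lambda-\dv(ADm_\lambda)+H(-Dm_\lambda,x)=1,&& x\notin\overline B_K(y),\\
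&m_\lambda=0,&& x\in\overline B_K(y).
\end{aligned}
\right.
\end{equation}
The constants $0$ and $1/\lambda$ are a subsolution and a supersolution. Comparison holds among bounded functions, and the nonlinear term can be written $b\cdot Dm_\lambda$ with $|b|\le M$. By standard elliptic theory \cite{CIL,GT}, there is therefore a unique bounded solution $m_\lambda(\cdot,y)$. It is nonnegative, globally Lipschitz, and of class ${\cal C}^2$ outside $\overline B_K(y)$. It depends continuously on the coefficients, hence measurably on $\omega$.

In the case \eqref{Geq}, $m_\lambda(x,y)$ is the infimum of the expectation of $\int_0^\sigma e^{-\lambda t}dt$, where $\sigma$ is the hitting time of $\overline B_K(y)$ by
\begin{equation}\label{sde}
X_t=x+\int_0^t\big(V(X_s)+\alpha_s\big)ds+\sqrt2\,W_t,\qquad|\alpha_s|\le1 .
\end{equation}
Here $W$ is a Brownian motion and the control $\alpha$ is adapted. Thus \eqref{discounted} is a semilinear problem with a random terminal time, like those of \cite{PS}.

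\begin{lemma}\label{lem:m}
Almost surely, for every $y$, the function $m_\lambda(\cdot,y)$ increases as $\lambda\downarrow0$ to a function $m(\cdot,y)$, which is a ${\cal C}^2$ solution of
\begin{equation}\label{meq}
-\dv(ADm)+H(-Dm,x)=1,\qquad x\notin\overline B_K(y).
\end{equation}
With $\ell(x,y)=\sup_{\overline B_K(x)}m(\cdot,y)$, we have for all $x,y,z$\\
(i) $c(|x-y|-K)\le m(x,y)\le\ell(x,y)\le C(|x-y|+R(y))$;\\
(ii) $m(x,z)\le m(x,y)+\ell(y,z)$ and $\ell(x,z)\le\ell(x,y)+\ell(y,z)$;\\
(iii) $\ell(x,y)\le m(x,y)+C(R(x)+R(y))$.
\end{lemma}
\begin{proof}
Monotonicity in $\lambda$ follows from comparison. By (H1.3), $m_\lambda$ satisfies \eqref{subsol}. Proposition \ref{prop:travel} then gives the upper bound in (i), and interior estimates give \eqref{meq}. For the lower bound, let $\varphi=c(|x-y|-K)$. If $c$ is small, $(1-e^{-\lambda\varphi})/\lambda$ is a bounded subsolution of \eqref{discounted} outside the ball, and we let $\lambda\to0$.

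The inequality
$$m_\lambda(\cdot,z)\le m_\lambda(\cdot,y)+\ell(y,z)$$
holds on $\overline B_K(y)\cup\overline B_K(z)$. It extends to $\R^d$ by comparison, which proves (ii).

If $|x-y|\le4K$, (iii) follows from (i). Otherwise let $S=\sup_{B_{2K}(x)}m(\cdot,y)$. By (i) and (ii), $\ell(x,y)\le S\le\ell(x,y)+CR(x)$. In $B_{2K}(x)$ the function $v=S-m(\cdot,y)$ is nonnegative and solves $\dv(ADv)+b\cdot Dv=1$ with $|b|\le M$. Harnack's inequality \cite[Theorems 8.17 and 8.18]{GT} gives
$$\ell(x,y)-m(x,y)\le v(x)\le C\Big(\inf_{B_K(x)}v+1\Big)=C\big(S-\ell(x,y)+1\big)\le CR(x),$$
which is (iii).
\end{proof}

\section{Homogenization of the viscous G-equation}
For uniformly continuous $g$, let $u^\eps$ be the unique viscosity solution of \eqref{pde} such that $u^\eps-g$ is bounded on bounded time intervals. Our main result is the following.

\begin{theorem}\label{th:main}
Assume {\bf (H1)}. There is a deterministic compact convex set $\cW\supset\overline B_1(\bV)$ such that, almost surely, for every uniformly continuous $g$,
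$$u^\eps(x,t)\xrightarrow{\eps\to0}u(x,t)=\max_{v\in\cW}g(x+tv)$$
locally uniformly in $\R^d\times[0,\infty)$. The limit is the viscosity solution of
\begin{equation}\label{limit}
\partial_tu=\bH(Du),\quad u(\cdot,0)=g,\qquad\text{where}\quad\bH(p)=\max_{v\in\cW}p\cdot v\ \ge\ |p|+\bV\cdot p .
\end{equation}
\end{theorem}

Condition (H1.4) cannot be weakened.

\begin{theorem}\label{th:sharp}
Let $d\ge2$, and let $\bV\in\R^d$ satisfy $|\bV|\ge1$. There are a unit vector $e$ and a bounded, Lipschitz, divergence free, stationary ergodic field $V$ of mean $\bV$, for which the following holds almost surely. There is no constant $a$ such that the solutions of \eqref{pde}, \eqref{Geq} with $g(x)=e\cdot x$ converge locally uniformly to $e\cdot x+at$.
\end{theorem}

The set $\cW$ comes from the large scale behaviour of the travel time. Put $m^\eps(x,y)=\eps\,m(x/\eps,y/\eps)$, so that
\begin{equation}\label{meps}
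-L_\eps m^\eps+H(-Dm^\eps,x/\eps)=1,\qquad|x-y|>\eps K .
\end{equation}
The next statement is proved in section \ref{sec:proofs}.

\begin{proposition}\label{prop:shape}
Assume {\bf (H1)}. There is a deterministic, convex, positively $1$-homogeneous function $\bm$, with $c|v|\le\bm(v)\le C|v|$, such that almost surely $m^\eps(x,y)\to\bm(y-x)$ locally uniformly in $(x,y)$.
\end{proposition}

\subsection{The homogenization property}
We set $\cW=\{\bm\le1\}$ and define $\bH$ as its support function. Then $p\cdot v\le\bH(p)\,\bm(v)$ for all $p,v$. The set $\{\bH\le1\}$ is the subdifferential of $\bm$ at $0$. It is therefore the closed convex hull of the gradients of $\bm$ at its points of differentiability \cite[Theorem 25.6]{Roc}. We shall use the functions $m^\eps$ as correctors in the perturbed test function method of Evans \cite{Eva}.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $\omega$ for which the convergence in Proposition \ref{prop:shape} holds, as well as \eqref{ergodic} for $V$.

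\medskip\noindent{\sc Step 1 : Relaxed limits.}
Let $g'$ be smooth, with bounded first and second derivatives. By \eqref{Lbound} and comparison, $|u^\eps-g'|\le\|g-g'\|_\infty+C_{g'}t$ for $\eps\le1$. Hence the upper and lower half-relaxed limits $u^+$ and $u^-$ of $u^\eps$ are within a bounded distance of $g$ on bounded time intervals, and equal $g$ at $t=0$.

\medskip\noindent{\sc Step 2 : $u^+$ is a subsolution of \eqref{limit}.}
Let $\varphi$ be smooth, and let $u^+-\varphi$ have a strict maximum at the centre $(x_0,t_0)$ of a closed ball $Q\subset\R^d\times(0,\infty)$. Put $p=D\varphi(x_0,t_0)$ and let $\eta>0$. There are finitely many $c_i\ge0$, and points $v_i\ne0$ at which $\bm$ is differentiable, such that
$$\sum_ic_i=\bH(p),\qquad q:=\sum_ic_iD\bm(v_i),\qquad|p-q|\le\eta .$$
As $T\to\infty$, $\bm(Tv_i-x)-\bm(Tv_i)\to-D\bm(v_i)\cdot x$ locally uniformly. Take a sequence $\eps_n\to0$ which realizes $u^+(x_0,t_0)$. If $T_n\to\infty$ slowly enough, then the oscillation on $Q$ of $q\cdot x+\sum_ic_im^{\eps_n}(x,T_nv_i)$ tends to zero. Let
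$$\varphi_n(x,t)=\varphi(x,t)-q\cdot x-\sum_ic_i\,m^{\eps_n}(x,T_nv_i).$$
For large $n$ this function is ${\cal C}^2$ on $Q$, and the maximum points of $u^{\eps_n}-\varphi_n$ on $Q$ tend to $(x_0,t_0)$. At these points, the subadditivity of $H$, \eqref{meps} and \eqref{Lbound} give
$$\partial_t\varphi\le L_{\eps_n}\varphi_n+H(D\varphi_n,x/\eps_n)\le\sum_ic_i+C\big(|D\varphi-q|+\eps_n|D^2\varphi|\big).$$
Letting $n\to\infty$ and then $\eta\to0$, we obtain $\partial_t\varphi(x_0,t_0)\le\bH(p)$.

\medskip\noindent{\sc Step 3 : $u^-$ is a supersolution of \eqref{limit}.}
Let $u^--\varphi$ have a strict local minimum at $(x_0,t_0)$, where $t_0>0$, and put $p=D\varphi(x_0,t_0)$. Choose $v$ with $\bm(v)=1$ and $p\cdot v=\bH(p)$, and let $y=x_0+v$. The function
$$x\longmapsto\bH(p)\,\bm(y-x)-p\cdot(y-x)$$
is nonnegative and vanishes at $x_0\neq y$. Let $\varphi^\eps=\varphi-p\cdot x-\bH(p)\,m^\eps(x,y)$. Along a sequence $\eps\to0$, the function $u^\eps-\varphi^\eps$ therefore has local minimum points which tend to $(x_0,t_0)$. Since $H(\cdot,x)$ is Lipschitz, \eqref{meps} gives at these points
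$$\partial_t\varphi\ge L_\eps\varphi^\eps+H(D\varphi^\eps,x/\eps)\ge\bH(p)-C\big(|D\varphi-p|+\eps|D^2\varphi|\big).$$
Hence $\partial_t\varphi(x_0,t_0)\ge\bH(p)$.

By the comparison principle for \eqref{limit}, $u^+=u^-$. This proves locally uniform convergence, and the Hopf--Lax formula identifies the limit.

\medskip\noindent{\sc Step 4 : $\cW$ contains $\overline B_1(\bV)$.}
Let $|\alpha|\le1$. By \eqref{meps} and (H1.3), the function $m^\eps=m^\eps(\cdot,0)$ satisfies
$$-L_\eps m^\eps-\dv\big((V(x/\eps)+\alpha)m^\eps\big)\le1,\qquad|x|>\eps K .$$
The field $(\dv A)(x/\eps)$ is bounded and is the divergence of $\eps A(x/\eps)$, so it tends to zero weakly-$*$. We may thus pass to the limit in the sense of distributions, and we get $(\bV+\alpha)\cdot D\bm\le1$ almost everywhere. As $\bm$ is Lipschitz and $\bm(0)=0$, it follows that $\bm(\bV+\alpha)\le1$.
\end{proof}

\subsection{Fast mean flows}
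\begin{proof}[Proof of Theorem \ref{th:sharp}]
It is enough to treat $d=2$, since in higher dimensions we can work in a plane containing $\bV$. Choose a unit vector $e$ with $\bV\cdot e=-1$. As in \cite{Zil}, we superpose two families of strips, a larger strip erasing the smaller ones.

\medskip\noindent{\sc Step 1 : The flow.}
For $k\ge4$ let $T_k=2^{k^2}$ and $w_k=T_k^{2/3}$. For even $k$, let $n_k=e$ and $a_k=0$. For odd $k$, let $n_k$ be a unit normal to $\bV$, and define $a_k\in\R$ by $a_kn_k^\perp=-2\bV$. Take independent random variables $\xi_k$, uniform on $[0,T_k]$, and let $s_k(x)\in[-T_k/2,T_k/2)$ be $x\cdot n_k-\xi_k$ modulo $T_k$. Let $\beta:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Put $\psi_3=0$ and
$$\psi_k=\Big(1-\beta\Big(\frac{s_k}{2w_k}\Big)\Big)\psi_{k-1}+a_ks_k\,\beta\Big(\frac{s_k}{w_k}\Big).$$
At each point at least one of the two terms vanishes. So $\|\psi_k\|_\infty\le Cw_k$, and
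$$\|D\psi_k\|_\infty\le\max\Big(\|D\psi_{k-1}\|_\infty+C\frac{w_{k-1}}{w_k},\,C\Big).$$
The first derivatives are thus bounded uniformly in $k$. So are the second derivatives, because $\|D^2\psi_k\|_\infty\le\max(\|D^2\psi_{k-1}\|_\infty+C/w_k,\,C)$.

Fix $N$. For $j>k$, the ball $B_{NT_k}$ meets $\{|s_j|\le4w_j\}$ with probability at most $(2NT_k+8w_j)/T_j$. These bounds are summable over all pairs $j>k$. Hence almost surely $\psi_k$ has a limit $\psi$, and $\psi=\psi_k$ on $B_{NT_k}$ for all large $k$. The field $V=\bV+(D\psi)^\perp$ is bounded, Lipschitz and divergence free. We take $N=\|V\|_\infty+4$. For large $k$, on $B_{NT_k}\cap\{|s_k|\le w_k\}$ we have $V=\bV$ if $k$ is even and $V=-\bV$ if $k$ is odd.

\medskip\noindent{\sc Step 2 : Two different speeds.}
For $\eps=1$, the solution at $(x,t)$ is the supremum over controls of the expectation of $e\cdot X_t$, where $X$ solves \eqref{sde}; see \cite{FS}. Start from a point $x_k$ with $s_k(x_k)=0$ and $|x_k|\le T_k$, and run until time $T_k$. The event $\{\sup_{t\le T_k}\sqrt2\,|W_t|\le w_k/4\}$ has probability tending to one. Its complement contributes $o(T_k)$ to the expected displacement, uniformly in the control. On this event $X$ stays in $B_{NT_k}$, and we distinguish two cases.

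If $k$ is odd, take $\alpha=0$. The path stays in the strip, and $e\cdot(X_{T_k}-x_k)\ge T_k-w_k$. If $k$ is even, the drift of $e\cdot X$ is nonpositive in the strip, whatever the control. So $e\cdot(X_t-x_k)$ cannot climb from $0$ to $w_k$. With $\eps_k=1/T_k$, we obtain almost surely
\begin{equation}\label{twospeeds}
\begin{aligned}
\liminf_{k\ \rm odd}\ \max_{|x|\le1}\big(u^{\eps_k}(x,1)-e\cdot x\big)&\ge1,\\
\limsup_{k\ \rm even}\ \min_{|x|\le1}\big(u^{\eps_k}(x,1)-e\cdot x\big)&\le0 .
\end{aligned}
\end{equation}
This excludes convergence to $e\cdot x+at$.

The law of $\psi$ is translation invariant. We replace it by one of its ergodic components under which \eqref{twospeeds} and the bounds on the derivatives hold almost surely. For any $z$, the quotient $(\psi(tz)-\psi(0))/t$ is bounded, tends to zero in probability as $t\to\infty$, and has expectation $\E D\psi(0)\cdot z$. Therefore $\E V(0)=\bV$.
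\end{proof}

\section{Proofs of Propositions \ref{prop:travel} and \ref{prop:shape}}\label{sec:proofs}
Three deterministic lemmas lead to Proposition \ref{prop:travel}. The last of them propagates a sublevel set from one scale to the next, with a loss in level which is summable over dyadic scales. In these lemmas, $C$ depends only on $d$ and $M$.

\subsection{A three point inequality}
For three real numbers whose increasing rearrangement is $a\le b\le c$, we denote the product $(b-a)(c-b)$ by $\langle\cdot,\cdot,\cdot\rangle$. This is a Lipschitz function on $[0,2]^3$. Given a function $\varphi$, let
$$\cT_\varphi(y,\rho)=\fint_{B_\rho(y)^3}\langle\varphi(x_1),\varphi(x_2),\varphi(x_3)\rangle\,dx_1dx_2dx_3 .$$
This quantity vanishes when $\varphi$ takes only two values in the ball.

\begin{lemma}\label{lem:three}
There is $C_0=C_0(d)$ such that, for $\varphi\in{\cal C}^1(\R^d;[0,2])$, $0\le\zeta\in{\cal C}_c(\R^d)$ and $\rho_0>0$,
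$$\int_0^{\rho_0}\!\!\int\zeta(y)\,\cT_\varphi(y,\rho)\,dy\,\frac{d\rho}{\rho^2}\le C_0\int\zeta^*|D\varphi|,\qquad\zeta^*(x)=\max_{|z-x|\le C_0\rho_0}\zeta(z).$$
\end{lemma}
\begin{proof}
{\sc Step 1 : A finite configuration.}
Suppose that the plane is coloured with three colours. Call a collinear triple of points \emph{alternating} if the colour of its middle point differs from the colours of both ends. We claim that there is a finite list of collinear triples, given by fixed barycentric coordinates with respect to a triangle, such that one of them is alternating whenever the three vertices have different colours.

Let $X,Y,Z$ be the vertices, in any order, and write $[XY](s)=X+s(Y-X)$. Assume that none of the triples met below is alternating. For $0<t<s<1$,
\begin{equation}\label{rule}
\text{if $[XY](s)$ has the colour of $X$, then so has $[XZ](t)$.}
\end{equation}
Indeed, the line through these two points meets the line $ZY$ at a point $S$ beyond $Y$, and $[XY](s)$ lies between $[XZ](t)$ and $S$. The triple $(Z,Y,S)$ forces $S$ to have the colour of $Y$. The triple $([XZ](t),[XY](s),S)$ then gives \eqref{rule}.

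The centroid has the colour of one vertex, say $X$. It lies between $[XY](2/3)$ and $[XZ](2/3)$, so one of these, say $[XY](2/3)$, has the colour of $X$. By \eqref{rule}, so has $[XZ](3/5)$. Now the midpoint of $YZ$ has the colour of $Y$ or that of $Z$. In the first case, \eqref{rule} gives the colour of $Y$ to $[YX](1/3)=[XY](2/3)$. In the second, it gives the colour of $Z$ to $[ZX](2/5)=[XZ](3/5)$. Both are contradictions. Over all orderings of the vertices we have used finitely many triples, and they form the list.

\medskip\noindent{\sc Step 2 : Counting along lines.}
For $0<s<s'<2$, colour a point $x$ according to which of $[0,s]$, $(s,s']$, $(s',2]$ contains $\varphi(x)$. Then $\langle\varphi(x_1),\varphi(x_2),\varphi(x_3)\rangle$ is the area of the set of $(s,s')$ for which $x_1,x_2,x_3$ have different colours.

Write $x_i=y+\rho\xi_i$. Fix noncollinear $\xi_1,\xi_2,\xi_3\in B_1$ and one triple of the list. This triple has the form $(x-\rho\alpha e,\,x,\,x+\rho\beta e)$ with $x=y+\rho z$. Here $e$ is a unit vector, $0<\alpha,\beta\le C$ and $|z|\le C$, and $e,\alpha,\beta,z$ do not depend on $(y,\rho)$. We must integrate $\zeta(y)\rho^{-2}$ over those $(y,\rho,s,s')$ for which the triple is alternating.

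Take $x$ as variable instead of $y$, and restrict it to a line parallel to $e$. For almost every $(s,s')$, the set $\Sigma$ of points of that line at which $\varphi\in\{s,s'\}$ is locally finite. If the triple is alternating and $x\notin\Sigma$, then $x$ lies in an interval $J$ between consecutive points of $\Sigma$, and $|J|\le\rho(\alpha+\beta)$. If $C_0$ is large, $\zeta(y)$ is at most the value of $\zeta^*$ at the left end of $J$. Since
$$\int_Jdx\int_{|J|/(\alpha+\beta)}^\infty\frac{d\rho}{\rho^2}=\alpha+\beta,$$
the integral in $(x,\rho)$ is at most $C\sum_{a\in\Sigma}\zeta^*(a)$. By the one dimensional area formula, the integral of this sum in $(s,s')$ is at most $C$ times the integral of $\zeta^*|D\varphi|$ along the line. It remains to integrate over the lines, to sum over the list, and to average over the $\xi_i$.
\end{proof}

\subsection{An approximate chain rule}
In this subsection and the next we work in $B_2$, under the following assumption.

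\medskip\noindent
{\bf (H2)} We have $0<\delta<1/3$, a Lipschitz function $\theta:B_2\to[0,1]$, and vector fields $V$ and $F$ on $B_2$, such that $\dv V=0$,
$$|V|\le M,\qquad\int_{B_2}|D\theta|\le M,\qquad\int_{B_2}|F|\le M\exp(-\delta^{-1/4}),$$
and, in the sense of distributions,
\begin{equation}\label{theta}
|D\theta|\le V\cdot D\theta+\dv F+\delta .
\end{equation}

To magnify the small values of $\theta$, we put
$$\Lambda=\log\frac1\delta,\qquad U=\frac1\Lambda\log\Big(1+\frac\theta\delta\Big),\qquad\Psi(t)=\delta(e^{\Lambda t}-1).$$
Then $\theta=\Psi(U)$ and $0\le U\le2$. Fix a smooth radial probability density $\chi$, positive in $B_1$ and zero outside. For a function $\varphi$, let $\varphi_\rho$ be its convolution with $\rho^{-d}\chi(\cdot/\rho)$. We have the crude bounds
\begin{equation}\label{crude}
\int_{B_2}|DU|\le\frac M\delta,\qquad\int_{B_{2-h}}|DU_h|\le\frac M\delta,\qquad\int_{B_{2-h}}|U-U_h|\le\frac{Mh}\delta .
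\end{equation}
We call a scale $h$ \emph{admissible} if $\delta^{-1/8}\le\log(1/h)\le\delta^{-1/4}$. Every positive power of an admissible scale tends to zero faster than every power of $\delta$.

\begin{lemma}\label{lem:chain}
Let $\eta>0$ and $0\le\zeta\in{\cal C}_c^\infty(B_2)$, and let $\Phi\in{\cal C}^2([0,2])$ satisfy $0\le\Phi'\le1$. Assume {\bf (H2)}, with $\delta$ small enough in terms of $d,M,\eta,\zeta,\Phi$, and put $f=\Phi(U)$. Then for every admissible $h$ there is $\rho\in[h^{1/2},h^{1/4}]$ such that
$$\int\zeta|Df_\rho|\le3M\int|f|\,|D\zeta|+\eta\int\zeta|DU_h|+\eta .$$
\end{lemma}
\begin{proof}
We use three parameters $\gamma\in(0,1/2)$, $\Gamma>1$ and $\kappa\in(0,1/2)$. They will be chosen in this order, depending only on $d,M,\eta$. We write $o(1)$ for terms which tend to zero with $\delta$, uniformly in $\theta,V,F,h$ and $\rho\in[h^{1/2},h^{1/4}]$. For small $\delta$, all the balls used below lie in a fixed compact subset of $B_{2-h}$. Let
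$$\mu=|D\theta|+\delta,$$
which we also regard as a measure.

\medskip\noindent{\sc Step 1 : Replacing $f$ by an affine function of $\theta$.}
Fix $\rho$ and $y\in\operatorname{supp}\zeta$, and let $B=B_\rho(y)$. For constants $a\in[0,(\delta\Lambda)^{-1}]$ and $b\in\R$, put
$$e=f-a\theta-b,\qquad{\cal E}=\frac1\rho\fint_B|e|,\qquad\Pi=a\,\mu_\rho(y).$$
We mollify \eqref{theta}, evaluate it at $y$ and multiply by $a$. Since $aV\cdot D\theta=V\cdot Df-\dv(eV)$ and $Df=aD\theta+De$, we obtain, with $C_1=C_1(d,M)$,
\begin{equation}\label{two}
\Pi\le S+C_1{\cal E},\qquad|Df_\rho(y)|\le\Pi+C_1{\cal E},
\end{equation}
where
$$S=(V\cdot Df)_\rho(y)+\frac C{\delta\rho}\fint_B|F|+\frac2\Lambda .$$

\medskip\noindent{\sc Step 2 : Choice of $a$ and $b$.}
Say that $(y,\rho)$ is \emph{bad} if $\fint_B\mu>\Gamma\mu_\rho(y)$.

\smallskip\noindent\textbf{Case 1:} $(y,\rho)$ is bad. We take $a=0$ and $b=\Phi(\fint_BU_h)$. By Poincar\'e's inequality,
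\begin{equation}\label{badE}
{\cal E}\le C\fint_B|DU_h|+\frac1\rho\fint_B|U-U_h| .
\end{equation}

\smallskip\noindent\textbf{Case 2:} $(y,\rho)$ is not bad. Let $t_-\le t_0\le t_+$ be quantiles of $U$ on $B$, of orders $\kappa$, $1/2$ and $1-\kappa$. Thus each of $\{U\le t_-\}$ and $\{U\ge t_+\}$ fills at least a fraction $\kappa$ of $B$, while $B'=B\cap\{U\notin[t_-,t_+]\}$ fills at most a fraction $2\kappa$. Choose $a$ and $b$ so that $\Phi-a\Psi-b$ vanishes at $t_-$ and $t_+$, with $a=0$ if $t_-=t_+$. Since $\Psi'\ge\delta\Lambda$, we have $0\le a\le(\delta\Lambda)^{-1}$.

If $s=t_+-t_->0$, then on $[t_-,t_+]$
$$0\le a\Psi''\le\frac{\Lambda^2s}{1-\exp(-\Lambda s)}\le\Lambda(1+\Lambda s)\le3\Lambda^2 .$$
Also $|\Phi''|\le\Lambda^2$ for small $\delta$. Hence $|e|\le2\Lambda^2(U-t_-)(t_+-U)$ on $B\setminus B'$. If $U(x_2)\le t_-\le U(x_1)\le t_+\le U(x_3)$, then
$$(U(x_1)-t_-)(t_+-U(x_1))\le\langle U(x_1),U(x_2),U(x_3)\rangle .$$
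Integrating over such triples, we get
\begin{equation}\label{middle}
\frac1{|B|}\int_{B\setminus B'}|e|\le\frac{2\Lambda^2}{\kappa^2}\,\cT_U(y,\rho)\le\frac{C\Lambda^2}{\kappa^2}\Big(\cT_{U_h}(y,\rho)+\fint_B|U-U_h|\Big).
\end{equation}

On $B'$ we have $|e|\le|U-t_0|+a|\theta-\Psi(t_0)|$. If a function $\varphi$ has median $\varphi^0$ on $B$, and $\widetilde\varphi$ is Lipschitz, then
$$\frac1{|B|}\int_{B'}|\varphi-\varphi^0|\le C\kappa^{1/d}\rho\fint_B|D\widetilde\varphi|+C\fint_B|\varphi-\widetilde\varphi| .$$
To see this, let $k=\fint_B\widetilde\varphi$, note that $|\varphi^0-k|\le2\fint_B|\varphi-k|$, and apply the H\"older and Sobolev--Poincar\'e inequalities to $\widetilde\varphi-k$. We use this bound with $(\varphi,\widetilde\varphi)=(U,U_h)$ and with $(\theta,\theta)$. Since $a\fint_B|D\theta|\le\Gamma\Pi$ in the present case,
\begin{equation}\label{tails}
\frac1{\rho|B|}\int_{B'}|e|\le C\kappa^{1/d}\Big(\Gamma\Pi+\fint_B|DU_h|\Big)+\frac C\rho\fint_B|U-U_h| .
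\end{equation}

\medskip\noindent{\sc Step 3 : An inequality for each $\rho$.}
We require $\kappa$ to be so small that the coefficient of $\Pi$ in \eqref{tails} is at most $1/(2C_1)$. By \eqref{badE}, \eqref{middle} and \eqref{tails}, in both cases $C_1{\cal E}\le\Pi/2+C{\cal R}$, where
$${\cal R}(y,\rho)=\big(\kappa^{1/d}+{\bf1}_{\{(y,\rho)\ \rm bad\}}\big)\fint_B|DU_h|+\frac{\Lambda^2}{\kappa^2\rho}\Big(\cT_{U_h}(y,\rho)+\fint_B|U-U_h|\Big).$$
Now \eqref{two} gives $\Pi\le2S+C{\cal R}$, and then $|Df_\rho(y)|\le3S+C{\cal R}$. The constants $a$ and $b$ no longer appear.

We multiply by $\zeta(y)$ and integrate. The term containing $F$ is $o(1)$, because $\int|F|\le Mh$ and $h/\rho\le h^{1/2}$. As $\dv V=0$,
$$\int\zeta\,(V\cdot Df)_\rho=-\int f\,V\cdot(D\zeta)_\rho\le M\int|f|\,|D\zeta|+o(1).$$
Therefore
\begin{equation}\label{eachrho}
\int\zeta|Df_\rho|\le3M\int|f|\,|D\zeta|+C\int\zeta(y)\,{\cal R}(y,\rho)\,dy+o(1).
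\end{equation}

\medskip\noindent{\sc Step 4 : Bad balls are rare.}
Let $N=\frac14\log(1/h)$. Let $\nu$ be the probability measure $d\rho/(N\rho)$ on $[h^{1/2},h^{1/4}]$. Since $N\ge\delta^{-1/8}/4$, we have $\Lambda^2/N=o(1)$.

Fix $x$ within distance $h^{1/4}$ of $\operatorname{supp}\zeta$. Let $\pi(x,\rho)$ be the fraction of $B_\rho(x)$ filled by the points $y\in\operatorname{supp}\zeta$ for which $(y,\rho)$ is bad. Put $c_\gamma=|B_1|\inf_{B_{1-\gamma}}\chi>0$. If one such $y$ satisfies $|x-y|\le(1-2\gamma)\rho$, then
$$\mu(B_{2\rho}(x))\ge\mu(B_\rho(y))>\Gamma c_\gamma\,\mu(B_{\gamma\rho}(x)).$$
Otherwise $\pi(x,\rho)\le2d\gamma$. Assume that $\Gamma c_\gamma>1$, and let $j(r)=\log\mu(B_r(x))$, which is increasing. In both cases
$$\pi(x,\rho)\le2d\gamma+\frac{j(2\rho)-j(\gamma\rho)}{\log(\Gamma c_\gamma)} .$$
The average of the numerator telescopes:
$$\int\big(j(2\rho)-j(\gamma\rho)\big)\nu(d\rho)\le\frac{\log(2/\gamma)}N\big(j(2h^{1/4})-j(\gamma h^{1/2})\big)\le3d\log\frac2\gamma .$$
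The last inequality holds for small $\delta$, because $\delta|B_r|\le\mu(B_r(x))\le C$ and $\Lambda/N=o(1)$. Thus
\begin{equation}\label{rare}
\int\pi(x,\rho)\,\nu(d\rho)\le\pi_0:=2d\gamma+\frac{3d\log(2/\gamma)}{\log(\Gamma c_\gamma)} .
\end{equation}

\medskip\noindent{\sc Step 5 : Conclusion.}
Let $\zeta^*$ be as in Lemma \ref{lem:three}, with $\rho_0=h^{1/4}$ and $C_0\ge1$. We average the error in \eqref{eachrho} with respect to $\nu$. For the first term of ${\cal R}$ we use Fubini's theorem and \eqref{rare}. For $\cT_{U_h}$ we use Lemma \ref{lem:three}, after multiplying $U_h$ by a cutoff equal to one near $\operatorname{supp}\zeta$. The term containing $U-U_h$ is $o(1)$ by \eqref{crude}. This gives
$$\iint\zeta\,{\cal R}\,dy\,\nu(d\rho)\le\Big(\kappa^{1/d}+\pi_0+\frac{C_0\Lambda^2}{\kappa^2N}\Big)\int\zeta^*|DU_h|+o(1).$$
By \eqref{crude} again, $\int\zeta^*|DU_h|\le\int\zeta|DU_h|+o(1)$. We now choose $\gamma$ small, then $\Gamma$ large, then $\kappa$ small, and finally $\delta$ small. The asserted inequality then holds on average over $\rho$, hence for some $\rho$.
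\end{proof}

\subsection{Growth of sublevel sets}
\begin{lemma}\label{lem:growth}
There are $c_0\in(0,|B_1|]$ and $\delta_0\in(0,1/3)$, depending only on $d$ and $M$, such that under {\bf (H2)} with $\delta\le\delta_0$,
$$|\{\theta=0\}\cap B_1|\ge c_0\quad\Longrightarrow\quad|\{\theta\le\sqrt\delta\}\cap B_2|\ge2^dc_0 .$$
\end{lemma}
\begin{proof}
{\sc Step 1 : A scale with bounded variation.}
Fix $0\le\zeta\in{\cal C}_c^\infty(B_2)$. We claim that for small $\delta$ there is an admissible $h$ such that
\begin{equation}\label{BV}
\int\zeta|DU_h|\le C_\zeta,
\end{equation}
where $C_\zeta$ depends only on $d,M,\zeta$. Let $J$ be the largest integer with $4^J\le\delta^{-1/8}$. Start from $h_0=\exp(-\delta^{-1/4})$. Let $h_{j+1}$ be the scale $\rho$ which Lemma \ref{lem:chain} provides for $h=h_j$, $\Phi(t)=t$ and $\eta=4^{-8}$. Since $\log(1/h_j)\ge4^{-j}\delta^{-1/4}$, the scales $h_0,\dots,h_J$ are admissible. The numbers $I_j=\int\zeta|DU_{h_j}|$ satisfy
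$$I_{j+1}\le C_\zeta+4^{-8}I_j,\qquad I_0\le C_\zeta/\delta\le C_\zeta4^{8(J+1)} .$$
Hence $h=h_J$ satisfies \eqref{BV}, with a larger $C_\zeta$.

\medskip\noindent{\sc Step 2 : The limit $\delta\to0$.}
Consider any sequence of data satisfying (H2) with $\delta_n\to0$, and let $U^n$ be the corresponding functions. By \eqref{BV} and \eqref{crude}, a subsequence converges in $L^1(B_2)$ to some $U^\infty$.

Let $\zeta$, $\Phi$ and $\eta$ be as in Lemma \ref{lem:chain}, and apply that lemma with a scale which satisfies \eqref{BV}. The mollified functions $f_\rho$ converge to $\Phi(U^\infty)$ in $L^1_{loc}$, since $\rho/\delta_n\to0$. By lower semicontinuity of the total variation, and because $\eta$ is arbitrary,
$$\int\zeta\,|D\Phi(U^\infty)|\le3M\int|\Phi(U^\infty)|\,|D\zeta| .$$
By homogeneity this holds for every nondecreasing $\Phi\in{\cal C}^2$. Let $\Phi$ converge boundedly and pointwise to $-{\bf1}_{[0,1/4]}$. The set $E=\{U^\infty\le1/4\}$ then satisfies
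$$\int\zeta\,|D{\bf1}_E|\le3M\int_E|D\zeta| .$$
We apply Sobolev's inequality to $\zeta{\bf1}_E$ and let $\zeta$ approach ${\bf1}_{B_r}$. The function $v(r)=|E\cap B_r|$ is Lipschitz, and we obtain $v^{1-1/d}\le C_2v'$ almost everywhere on $(0,2)$, with $C_2=C_2(d,M)$. Consequently
\begin{equation}\label{density}
|E\cap B_1|>0\quad\Longrightarrow\quad|E|\ge(dC_2)^{-d}.
\end{equation}

\medskip\noindent{\sc Step 3 : Conclusion.}
Let $c_0=\min\big(|B_1|,(4dC_2)^{-d}\big)$. If no $\delta_0$ is suitable, there are counterexamples $\theta^n$ with $\delta_n\to0$, to which we apply Step 2. Since $U^n=0$ on $\{\theta^n=0\}$, we have $|E\cap B_1|\ge c_0$. Since $U^n\le1/2$ implies $\theta^n\le\sqrt{\delta_n}$, \eqref{density} gives, along the subsequence,
$$\liminf_n|\{\theta^n\le\sqrt{\delta_n}\}|\ge|E|>2^dc_0 .$$
This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:travel}}
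We may assume that $y=0$ and $R(0)<\infty$. For $k\ge0$ put $w^k=(w-k)^+$, and let $0\le\zeta\in{\cal C}_c^\infty(\R^d)$. We test \eqref{subsol} with $\zeta\Phi'(w)$, where $\Phi$ is smooth, convex, and zero on a neighbourhood of $(-\infty,k]$. We drop the term $-\zeta\Phi''(w)ADw\cdot Dw\le0$, and let $\Phi'$ increase to ${\bf1}_{(k,\infty)}$. This gives
\begin{equation}\label{kato}
\int\zeta|Dw^k|\le-\int ADw^k\cdot D\zeta+\int\zeta\,V\cdot Dw^k+\int_{\{w>k\}}\zeta .
\end{equation}
After integration by parts,
\begin{equation}\label{cacc}
\int\zeta|Dw^k|\le C\int w^k\big(|D\zeta|+|D^2\zeta|\big)+\int_{\{w>k\}}\zeta .
\end{equation}

\medskip\noindent{\sc Step 1 : Coercivity on average.}
In \eqref{kato} take $k=0$ and $\zeta=\zeta^0(\cdot/r)$, where $\zeta^0$ is a fixed cutoff equal to $1$ on $B_1$ and supported in $B_2$. With $\overline w=\fint_{B_{2r}}w$, we have
$$\int\zeta\,V\cdot Dw\le|\bV|\int\zeta|Dw|-\int(w-\overline w)(V-\bV)\cdot D\zeta .$$
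By the definition of $\Theta$ and Poincar\'e's inequality, there is $C_3=C_3(d,M)$ such that
$$(1-|\bV|)\fint_{B_r}|Dw|\le C_3+C_3\,\Theta(0,r)\fint_{B_{2r}}|Dw| .$$
We choose $\vartheta=(1-|\bV|)/(2C_3)$. The supremum of $\fint_{B_r}|Dw|$ over $r\ge R(0)$ is finite, as $w$ is Lipschitz. So the last term can be absorbed, and this supremum is at most $C$. Hence
\begin{equation}\label{meanosc}
\fint_{B_{2r}}|w-\overline w|\le Cr,\qquad r\ge R(0).
\end{equation}

\medskip\noindent{\sc Step 2 : The supremum is close to the mean.}
Let $r\ge R(0)$. Since $r\ge1$, the function $v(x)=w(rx)/r$ also satisfies \eqref{cacc}. We use De Giorgi's iteration. For $a\ge1$ put
$$k_j=\frac{\overline w}r+a(1-2^{-j}),\qquad B^j=B_{1+2^{-j}},\qquad I_j=\int_{B^j}(v-k_j)^+ .$$
Then $|\{v>k_{j+1}\}\cap B^j|\le2^{j+1}I_j/a$. Take a cutoff $\zeta$ between $B^{j+1}$ and $B^j$. The H\"older and Sobolev inequalities for $\zeta(v-k_{j+1})^+$, together with \eqref{cacc}, give
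$$I_{j+1}/a\le C\,8^j\,(I_j/a)^{1+1/d} .$$
By \eqref{meanosc}, $I_0\le C$. So $I_j\to0$ when $a$ is a large enough constant, which means that
\begin{equation}\label{sup}
\sup_{B_r}w\le\overline w+Cr .
\end{equation}

\medskip\noindent{\sc Step 3 : A low sublevel set is large.}
Let $r_j=2^jK$, let $r=r_n$ with $n\ge1$, and let $S=\sup_{B_r}w$. We show that if $K$ and $C_4$ are large enough in terms of $d$ and $M$, then
\begin{equation}\label{low}
S\ge C_4r\quad\Longrightarrow\quad|\{w\le S/2\}\cap B_r|\ge c\,r^d .
\end{equation}
Assume $S\ge C_4r$. For $0\le j\le n-2$ define
$$\delta_j=\max\Big(\frac{r_j}S,\ \frac1{(\log r_j)^4}\Big),\qquad l_0=0,\qquad l_{j+1}=l_j+S\sqrt{\delta_j} .$$
For $K\ge2$ we have
\begin{equation}\label{summable}
\sum_{j=0}^{n-2}\sqrt{\delta_j}\le\frac C{\sqrt{C_4}}+\frac C{\log K} .
\end{equation}

The function $\theta(x)=(w(r_jx)-l_j)^+/S$ has values in $[0,1]$ on $B_4$. By \eqref{kato}, it satisfies \eqref{theta} with $\delta=\delta_j$, with the field $V(r_j\,\cdot)$, and with $F=r_j^{-1}A(r_j\,\cdot)D\theta$. By \eqref{cacc}, $\int_{B_2}|D\theta|\le C$. Therefore
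$$\int_{B_2}|F|\le\frac C{r_j}\le C\exp(-\delta_j^{-1/4}).$$
So the bounds of (H2) hold with $M$ replaced by a constant which depends only on $d$ and $M$. Let $c_0$ and $\delta_0$ be given by Lemma \ref{lem:growth} for that constant. Choose $K$ and $C_4$ such that the right side of \eqref{summable} is at most $\min(1/2,\sqrt{\delta_0})$.

The inequality
$$|\{w\le l_j\}\cap B_{r_j}|\ge c_0r_j^d$$
holds for $j=0$, because $w=0$ on $B_K$. Lemma \ref{lem:growth} carries it from $j$ to $j+1$, as long as $j\le n-2$. Since $l_{n-1}\le S/2$, this proves \eqref{low}.

\medskip\noindent{\sc Step 4 : Conclusion.}
Given $x$, let $r=r_n$, where $n\ge1$ is the least integer with $r_n>\max(|x|,R(0))$. Suppose that $S\ge C_4r$. Then \eqref{low} and \eqref{meanosc} give $\overline w\le S/2+Cr$. Inserting this in \eqref{sup}, we get $S\le Cr$. In either case $w(x)\le S\le Cr\le C(|x|+R(0))$.\hfill$\Box$

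\subsection{Proof of Proposition \ref{prop:shape}}
By Lemma \ref{lem:R} and Lemma \ref{lem:m} (iii), we may replace $m$ by $\ell$. Uniqueness for \eqref{discounted} gives $\ell(x+z,y+z,\omega)=\ell(x,y,\tau_z\omega)$. By Lemma \ref{lem:m} (i) and (ii), for $x,y,x',y'\in B_t$,
\begin{equation}\label{equi}
|\ell(x,y)-\ell(x',y')|\le C\big(|x-x'|+|y-y'|+R^*(t)\big).
\end{equation}

\medskip\noindent{\sc Step 1 : Limits along rays.}
We do not know that $\ell$ is integrable. As in \cite{CS}, we therefore apply the subadditive theorem along a random sequence. Fix $v\ne0$, and $k$ such that $\Omega_k=\{R(0)\le k\}$ has positive probability. On $\Omega_k$, let $0=n_0<n_1<\cdots$ be the successive integers $n$ for which $R(nv)\le k$. The first return map of $\tau_v$ to $\Omega_k$ preserves the restriction of $\Prb$, and $\int_{\Omega_k}n_1\,d\Prb\le1$ by Kac's lemma.

The process $\ell(n_iv,n_jv)$ is nonnegative, subadditive and stationary for this map. It is integrable, since $\ell(0,n_1v)\le C(n_1|v|+k)$. By the theorems of Kingman and Birkhoff (see \cite{Kre}), $\ell(0,n_jv)/j$ and $n_j/j$ have finite limits almost surely on $\Omega_k$, and the second limit is at least one. In particular $n_{j+1}/n_j\to1$. By \eqref{equi} and Lemma \ref{lem:R}, $\ell(0,tv)/t$ converges as $t\to\infty$, almost surely on $\Omega_k$. Letting $k\to\infty$, we get convergence almost surely on $\Omega$.

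By \eqref{equi} the limit is invariant under all translations. It is therefore a constant $\bm(v)$, and $\bm$ is positively homogeneous and Lipschitz. Using rational $v$ and \eqref{equi} once more, we obtain almost surely
\begin{equation}\label{origin}
\ell(0,z)-\bm(z)=o(|z|)\quad\text{as }|z|\to\infty .
\end{equation}

\medskip\noindent{\sc Step 2 : Moving the starting point.}
Let $\eta\in(0,1)$ and $N\ge1$. By \eqref{origin}, for some $b<\infty$ the event
$$\Omega'=\big\{|\ell(0,z)-\bm(z)|\le\eta|z|+b\ \text{ for all }z\in\Z^d\big\}$$
has positive probability. Apply \eqref{ergodic} to ${\bf1}_{\Omega'}(\tau_x\omega)$. Almost surely, for large $t$, each $x\in B_{Nt}$ is then within distance $\eta t$ of a point $x'$ with $\tau_{x'}\omega\in\Omega'$. Given $y\in B_{Nt}$, choose $z\in\Z^d$ with $|x'+z-y|\le\sqrt d$, and compare $\ell(x,y)$ with $\ell(x',x'+z)$ by \eqref{equi}. This yields
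$$\limsup_{t\to\infty}\ \frac1t\sup_{x,y\in B_{Nt}}|\ell(x,y)-\bm(y-x)|\le CN\eta .$$
As $\eta$ and $N$ are arbitrary, the convergence is locally uniform. In the limit, Lemma \ref{lem:m} (ii) shows that $\bm$ is subadditive, hence convex, and Lemma \ref{lem:m} (i) gives $c|v|\le\bm(v)\le C|v|$.\hfill$\Box$

\end{document}
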